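\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cc{{\mathfrak c}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\br}{br}
\title{The finite orbits of the automorphism groups and the Frobenius endomorphisms of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A large group of automorphisms of a complex K3 surface with no invariant curve is known to have only finitely many finite orbits. Over $\overline{\F}_p$ every orbit is finite. We determine all but finitely many of these orbits for every supersingular K3 surface in characteristic $p>13$: they are the sets of points of a given degree over a canonical finite field. If the surface is not defined over a finite field, it has only finitely many finite orbits. The same results hold for a class of K3 surfaces of finite height.
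\end{abstract}

\section{Introduction}

Let $X$ be a projective K3 surface over an algebraically closed field $k$. Over the complex numbers, $\Aut(X)$ acts on the two-forms and the transcendental cycles through a finite group. Jang proved analogous results in odd characteristic, and showed that an automorphism whose action on the two-forms has high order can determine the height and the Artin invariant, \cite{J}. These representations see only a finite quotient of $\Aut(X)$. In this paper we study the action of the whole group on the points of $X$, and we recover the Frobenius endomorphism from its finite orbits.

In characteristic zero finite orbits are rare. Cantat and Dujardin proved that a subgroup of $\Aut(X)$ which contains a parabolic element and preserves no curve has finitely many of them, \cite{CD}; see also \cite{CTZ}. Over $\overline{\F}_p$ all orbits are finite, and the problem is to decide when two points lie in the same orbit. The model result concerns the affine Markoff surface. By the work of Bourgain, Gamburd and Sarnak and of Chen, its non-zero $\F_p$-points form one orbit when $p$ is large, \cite{BGS}, \cite{Ch}. Fuchs, Litman, Silverman and Tran raised the problem for K3 surfaces in $(\PP^1)^3$, \cite{FLST}, and O'Dorney explained an example whose points split into two invariant sets of about equal size, \cite{OD}.

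We fix $p$ and treat all finite fields of characteristic $p$ at once. This brings in a difficulty which does not occur over a prime field. Every subfield gives an invariant set, so an orbit of intermediate size cannot be ruled out. One has to show that it comes from a subfield.

Assume $k$ has characteristic $p\ge 13$. An elliptic fibration is not required to have a section. We consider the following condition.

\begin{quote}
$(*)$ The Picard number $\rho(X)$ is at least $14$, the surface $X$ has two different elliptic fibrations all of whose fibers are irreducible, and $\Aut(X)$ acts faithfully on $NS(X)$.
\end{quote}

Every supersingular K3 surface in characteristic $p>13$ satisfies $(*)$ (Proposition \ref{ss}). If $X$ satisfies $(*)$ and is defined over a finite field, there is a smallest field $\F_q$ over which $X$ has a model $X_0$ with trivial Galois action on $NS(X)$. This model is unique, and all automorphisms of $X$ are defined over $\F_q$ (Lemma \ref{split}). Hence $\Aut(X)$ preserves each of the sets
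$$P_n=\{x\in X_0(\overline{\F}_q) : \F_q(x)=\F_{q^n}\}.$$
Our main result says that, with finitely many exceptions, the degree is the only invariant of a point.

\medskip
\noindent THEOREM \ref{main}. Assume $p\ge13$ and $X$ satisfies $(*)$.

(1) If $X$ is defined over a finite field, $\Aut(X)$ acts transitively on $P_n$ for all sufficiently large $n$. Apart from these sets there are only finitely many finite orbits in $X(k)$.

(2) If $X$ is not defined over a finite field, there are only finitely many finite orbits in $X(k)$.

\medskip
\noindent COROLLARY \ref{sscor}. Let $X$ be a supersingular K3 surface over $\overline{\F}_p$ with $p>13$. Outside a finite set, two points $x$ and $y$ lie in the same orbit of $\Aut(X)$ if and only if $\F_q(x)=\F_q(y)$.

\medskip
The theorem resembles the result of Larsen and Pink that a sufficiently general finite subgroup of a simple algebraic group is essentially the fixed group of a Frobenius map, \cite{LP}. Here too the main step is to construct a Frobenius map from a finite set (Theorem \ref{frob}).

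For this we use Stepanov's method. For subgroups of the multiplicative group it was developed in \cite{HK} and \cite{CZ}, and it was applied to orbits in \cite{BGS}. It gives bounds when the subgroups are small compared with $p$. We work with subgroups of elliptic curves which are much larger than $p$, where such bounds are false. We prove an inverse theorem instead: if a curve contains too many points of a finite subgroup, these points satisfy a Frobenius equation (Theorem \ref{inv}). Once the field has been found, transitivity follows from the Weil bound, as in the last stage of \cite{BGS}, and from a sieve for primitive points in the manner of \cite{GM} and \cite{HV}.

The method needs a large Mordell--Weil rank. It does not apply to the general surface of \cite{FLST}, which has Picard number $3$, and it does not identify the finitely many exceptional orbits.

\section{Elliptic fibrations with irreducible fibers}

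In this section we collect the facts on K3 surfaces which are used later. Our general reference is \cite{Hu}. The field $k$ is algebraically closed of characteristic $p\ge13$. For $Q=p^j$ and a variety $V$ over $k$, the relative Frobenius morphism is written $\Fr^j:V\to V^{(Q)}$.

\begin{prop}\label{ss}
A supersingular K3 surface in characteristic $p>13$ satisfies $(*)$.
\end{prop}
\begin{proof}
The Picard number is $22$, and the action on $NS(X)$ is faithful, \cite{Og1}. Shioda proved that for $p>7$, $p\neq13$, the surface $X_1$ of Artin invariant $1$ has an elliptic fibration of Mordell--Weil rank $20$, \cite{Sh}. Its fiber class is isotropic and orthogonal to no $(-2)$-class.

By the classification of the N\'eron--Severi lattices, \cite{RS}, $NS(X)$ is a sublattice of finite index in $NS(X_1)$. So it contains a primitive class with the same two properties. After a change of sign and reflections this class is nef, and it defines an elliptic fibration with irreducible fibers. Finally $X$ has an automorphism whose characteristic polynomial on $NS(X)$ is a Salem polynomial of degree $22$, \cite{Yu}. It carries this fibration to a different one.
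\end{proof}

From now on $X$ satisfies $(*)$. A \emph{$Q$-Frobenius} of $X$ is a morphism $\Phi=\sigma^{-1}\circ\Fr^j$, where $Q=p^j>1$ and $\sigma:X\to X^{(Q)}$ is an isomorphism. We call it \emph{split} if $\Phi^*=Q$ on $NS(X)$. By Lang's theorem applied to the section ring of an ample line bundle, a split $Q$-Frobenius is the same thing as a model over $\F_Q$ with trivial Galois action on $NS(X)$. So a split Frobenius exists if and only if $X$ is defined over a finite field.

\begin{lem}\label{split}
For each $Q$ there is at most one split $Q$-Frobenius $\Phi_Q$, and it commutes with $\Aut(X)$. If $q$ is the least $Q$ which occurs, every split Frobenius is a power of $\Phi_q$.
\end{lem}
\begin{proof}
Two split $Q$-Frobenius morphisms differ by an automorphism acting trivially on $NS(X)$, so they are equal. In particular $\Phi_Q$ equals each of its conjugates. If $Q>q$, then $\Phi_Q=\Psi\circ\Phi_q$ for a split $(Q/q)$-Frobenius $\Psi$, and we conclude by induction.
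\end{proof}

Let $f:X\to\PP^1$ be an elliptic fibration with irreducible fibers and fiber class $F$. Its singular fibers are of type $I_1$ or $II$. Its Jacobian $J$ is a K3 surface with the same fibers. The Mordell--Weil group $A$ of $J$ is free of rank $r=\rho(X)-2\ge12$ and acts on $X$ by translations $\tau_s$. The height is a positive definite quadratic form on $A$, and its value at $s\ne0$ is $4+2(s\cdot 0)$.

Let $G$ be the class of a second such fibration. Since $F+G$ is ample, its stabilizer in $\Aut(X)$ is finite. So the classes $\tau_s^*G$ are pairwise different, and their degrees are unbounded. As $F\cdot\tau_s^*G$ is constant, $G\cdot\tau_s^*G$ is unbounded. We may therefore fix two fibrations $f_1,f_2$ with irreducible fibers, each having infinitely many conjugates under $\Aut(X)$, such that
$$d=F_1\cdot F_2>24.$$
Let $A_1,A_2$ be their Mordell--Weil groups. Everything below is symmetric in the two indices. The class $\tau_s^*F_2-F_2$, for $s\in A_1$, restricts to $\pm ds$ on the generic fiber of $f_1$. Hence
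\begin{equation}\label{span}
F_1\text{ and the classes }\tau_s^*F_2\ (s\in A_1)\text{ span }NS(X)\otimes\Q .
\end{equation}

All $A_i$-orbits in a smooth fiber $f_i^{-1}(b)$ have the same cardinality $t_i(b)$, the order of the image of $A_i$ in the Jacobian of that fiber. Let $\Lambda_i(T)$ be the set of $b$ with smooth fiber and $t_i(b)\le T$. The constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $X,f_1,f_2$. The first lemma is the counting argument of Gupta and Murty, \cite{GM}.

\begin{lem}\label{small}
$|\Lambda_i(T)|\ll T^{7/6}$ for $T\ge1$.
\end{lem}
\begin{proof}
Fix a subgroup $\Z^{12}\subset A_i$. If $t_i(b)\le T$, the box principle gives a non-zero $s\in\Z^{12}$ with coordinates $O(T^{1/12})$ which vanishes at $b$. There are $O(T)$ such sections. Each has height $O(T^{1/6})$, so it vanishes at $O(T^{1/6})$ points.
\end{proof}

\begin{lem}\label{few}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\Omega\subset X(k)$ is a finite $\Aut(X)$-invariant set, then any $\delta|\Omega|^{1/2}$ or fewer fibers of $f_i$ together contain at most $\varepsilon|\Omega|$ points of $\Omega$. In particular, for each $N$ there are only finitely many orbits with at most $N$ points.
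\end{lem}
\begin{proof}
Choose $m\ge2/\varepsilon$ automorphisms $\gamma_l$ such that the fibrations $f_i\gamma_l$ are different, and let $D$ bound the intersection numbers of their fibers. For finite $\Lambda\subset\PP^1$, the sets $\Omega\cap(f_i\gamma_l)^{-1}(\Lambda)$ have the same cardinality, and two of them share at most $D|\Lambda|^2$ points. So
$$m\,|\Omega\cap f_i^{-1}(\Lambda)|\le|\Omega|+m^2D|\Lambda|^2 .$$
This proves the first claim. The orbits with at most $N$ points all lie in the singular fibers and the fibers over $\Lambda_i(N)$. By the first claim a finite union of them has bounded size.
\end{proof}

\begin{lem}\label{ram}
The finite morphism $(f_1,f_2):X\to\PP^1\times\PP^1$ is separable. Its ramification divisor $R\in|2F_1+2F_2|$ contains no fiber of $f_1$ or $f_2$.
\end{lem}
\begin{proof}
The section $df_i$ of $\Omega^1_X(2F_i)$ has a finite zero scheme, of length $c_2=24$. Suppose $df_1\wedge df_2$ vanishes on a fiber $E$ of $f_2$. On the normalization of $E$, the ratio $df_1/df_2$ is then a non-zero rational section of a line bundle of degree $2d$. Its order at a point is at most the order of the pulled back section $df_1$. If the zero scheme of $df_1$ has length $m$ at $x$, its ideal contains $\mathfrak m_x^m$. The multiplicity of $E$ at $x$ is at most $2$, so the branches at $x$ contribute at most $2m$. Hence $2d\le48$, contrary to the choice of $d$.
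\end{proof}

For $b\in\PP^1$ put $E_b=f_1^{-1}(b)$ and $\br(b)=f_2(R\cap E_b)$. If $E_b$ is smooth, $f_2:E_b\to\PP^1$ is separable of degree $d$, and $\br(b)$ is its non-empty set of branch points. We call two smooth fibers $E_b,E_{b'}$ \emph{unlinked} if $\br(b)\cap\br(b')=\emptyset$. By Lemma \ref{ram}, a smooth fiber is unlinked to all but $O(1)$ fibers.

For unlinked fibers the curve $E_b\times_{\PP^1}E_{b'}$ is smooth, because near each point it is \'etale over one of the factors. It is an ample divisor of bidegree $(d,d)$ in $E_b\times E_{b'}$, so it is connected of genus $d^2+1$.

\section{Finite subgroups on a curve in an abelian surface}

In this section the implied constants depend only on $d$.

\begin{lem}\label{sidon}
Let $\Gamma$ be an irreducible curve in an abelian surface, with $\Gamma^2\ll1$. If $\Gamma$ is not a translate of an elliptic curve, it contains $O(t^{1/2})$ points of any coset of a subgroup $H$ of order $t$.
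\end{lem}
\begin{proof}
We have $\Gamma^2>0$. The group of translations preserving $\Gamma$ is finite, and its order is at most $\Gamma^2$, since $\Gamma$ is pulled back from the quotient by this group. Any other translate meets $\Gamma$ in at most $\Gamma^2$ points. If $n$ is the number in question, sorting pairs of points by their difference in $H$ gives $n^2\le\Gamma^2(n+t)$.
\end{proof}

\begin{thm}\label{inv}
Let $E,E'$ be elliptic curves over $k$, and let $Z\subset E\times E'$ be a smooth curve numerically equivalent to $d(E\times0+0\times E')$. Let $H\subset E(k)$ and $H'\subset E'(k)$ be subgroups with orders in $[T,2T]$, where $T$ is sufficiently large. Assume $\Sigma\subset Z\cap(H\times H')$ has at least $T^{9/11}$ points. Then there are $Q=p^j$ with $1<Q\ll T^{13/11}$, a smooth projective curve $C$ of genus at least $2$, and finite separable morphisms $u:Z\to C$ and $v:Z^{(Q)}\to C$ such that
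$$u(z)=v(\Fr^jz)$$
for all but $O(T^{4/11})$ points $z\in\Sigma$.
\end{thm}

\begin{proof}
Let $g=d^2+1$ be the genus of $Z$. Put $B=E/H\times E'/H'$, let $\Theta$ be its product principal polarization, and let $\psi:Z\to B$ be the natural unramified map. Then $\psi(\Sigma)=0$. The projection formula gives
\begin{equation}\label{degpsi}
\deg\psi^*\Theta\asymp T,\qquad \deg\psi^*\cO(C_0)\ge T\quad\text{for every curve }C_0\subset B.
\end{equation}
We work on the threefold $W=Z\times B$. Let $P$ be the class of a fiber of $W\to Z$, let $G$ be the graph of $\psi$, and put $G_0=Z\times0$.

\medskip
\noindent{\bf Step 1: an auxiliary surface.}
Put $a=\lceil c_1T^{2/11}\rceil$ for a large constant $c_1$, and $m=\lfloor a^2/(4g)\rfloor$. Let $L$ be a line bundle of degree $a^2$ on $Z$. The bundle $L\boxtimes\cO(a\Theta)$ has at least $a^2(a^2-g+1)$ independent sections. Pull it back by
$$Z\times Z\to W,\qquad(z,z')\mapsto(z,\psi(z)-\psi(z')),$$
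and restrict it to $m$ times the diagonal. The result has a filtration with quotients $L\otimes\omega_Z^i$, $0\le i<m$, so it has at most $m(a^2+2gm+1)<a^4/2$ independent sections. Hence some non-zero section $s$ of $L\boxtimes\cO(a\Theta)$ restricts to zero.

Taking $z'\in\Sigma$, we see that $s|_G$ vanishes to order at least $m$ at every point of $\Sigma$. The bundle has degree $O(aT)$ on $G$, while $m|\Sigma|\gg c_1aT$. So $s|_G=0$ if $c_1$ is large enough. Let $S$ be a prime component of the divisor of $s$ which contains $G$.

Every prime divisor on $W$ is nef. Indeed, it is either a fiber of $W\to Z$, or it can be moved off any given point by a translation of $B$. Comparing $S$ with $a\Theta+a^2P$ we obtain
\begin{equation}\label{bounds}
0\le S^3\ll a^4,\quad S^2\Theta\ll a^3,\quad SP\Theta\le 2a,\quad S\cdot G_0\le a^2,\quad S\cdot G\ll aT.
\end{equation}
Since $S$ meets $G_0$ in at least $|\Sigma|>a^2$ points, it also contains $G_0$.

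\medskip
\noindent{\bf Step 2: $S^3=0$.}
Let $S'$ be the image of $S$ under the automorphism $(z,y)\mapsto(z,y-\psi(z))$ of $W$, which takes $G$ to $G_0$. The surface $S'$ is not of the form $Z\times C_0$, since otherwise $S\cdot G_0\ge T$ by \eqref{degpsi}. So $S'\to B$ is generically finite, of degree $S\cdot G>0$.

Let $Q_1=p^e$ be the largest power of $p$ such that $S'=(\Fr^e\times1)^*S''$ for a divisor $S''$ on $Z^{(Q_1)}\times B$. It divides $S\cdot G$. The divisor $S''$ is prime and contains $Z^{(Q_1)}\times0$. Differentiating local equations of $S''$ along the first factor gives a section of $\cO(S'')\otimes\omega_{Z^{(Q_1)}}$ on $S''$. This section is not zero, for otherwise the ideal of $S''$ would descend to $Z^{(pQ_1)}\times B$ by Cartier descent. It vanishes on $Z^{(Q_1)}\times0$.

Pull its zero divisor back by the flat map $\Fr^e\times1$ and return to the original coordinates. We find that
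$$S\cdot\bigl(S+(2g-2)Q_1P\bigr)-G$$
is the class of an effective $1$-cycle. Intersecting with $\Theta$ gives $T\ll a^3+aQ_1$. Since $a^5=o(T)$,
\begin{equation}\label{Q1}
S\cdot G\ge Q_1\gg T/a,\qquad a^4=o(Q_1).
\end{equation}
But $S^3=S'^3=Q_1S''^3$ is divisible by $Q_1$. So \eqref{bounds} forces $S^3=0$.

\medskip
\noindent{\bf Step 3: the fibers of $S$ are translates of one curve.}
Let $\lambda$ be the numerical class of the fibers $S_z\subset B$. If $\lambda^2=0$, all $S_z$ are unions of translates of one elliptic curve $B_0$. Then $S$ is the preimage of an irreducible curve in $Z\times B/B_0$. That curve contains the image of $G$, so $S'=Z\times B_0$, which we have excluded. Therefore $\lambda$ is ample.

There are then a finite cover $Z_1\to Z$ by a smooth curve and a morphism $\xi_1:Z_1\to B$ such that the divisors $S_z-\xi_1(z_1)$, with $z_1$ over $z$, are all linearly equivalent. By the seesaw principle they form the divisor of a section of a bundle $L_1\boxtimes L_2$ on $Z_1\times B$. Its cube is $3\lambda^2\deg L_1$, so $\deg L_1=0$ by Step 2. As $L_1$ has a non-zero section, it is trivial. Hence
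$$S_z=D+\xi_1(z_1)$$
for a fixed ample divisor $D$.

Let $\bar B$ be the quotient of $B$ by the finite group of points of $B(k)$ which preserve $D$. Let $\bar D\subset\bar B$ be the reduced image of $D$, and let $\bar\psi:Z\to\bar B$ be induced by $\psi$. The image $\xi(z)$ of $\xi_1(z_1)$ in $\bar B$ depends only on $z$. So $\xi$ becomes a morphism after composition with a power of Frobenius. The image of $S$ in $Z\times\bar B$ is homeomorphic to $Z\times\bar D$, so $\bar D$ is irreducible and $D$ is a multiple of its pullback. We have $0<\bar D^2\le\lambda^2\le2a^2$. Thus the normalization $\tilde D$ of $\bar D$ has genus at least $2$, and only $O(a^2)$ of its points lie over singular points.

\medskip
\noindent{\bf Step 4: the Frobenius equation.}
Since $G_0$ and $G$ lie on $S$, both $-\xi$ and $\bar\psi-\xi$ map $Z$ into $\bar D$, and these two maps agree on $\Sigma$. The second is not constant, because $S'$ is not a product. If the first were constant, $S$ would be $Z\times\psi(Z)$. The separable map $Z\to\psi(Z)$ would have bounded degree by the Hurwitz formula, and $T\ll SP\Theta\le2a$ would follow. So both maps are non-constant.

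Their lifts to $\tilde D$ can be written $u_0\circ\Fr^\alpha$ and $v_0\circ\Fr^\beta$ with $\alpha,\beta\in\Z$ and $u_0,v_0$ separable. The degrees of $u_0$ and $v_0$ are at most $g-1$. Therefore the two lifts agree at all but $O(a^2)$ points of $\Sigma$. Computed on $Z_1$, the numbers $S\cdot G_0$ and $S\cdot G$ are the same positive multiple of $p^\alpha\deg u_0$ and $p^\beta\deg v_0$ respectively. So
$$p^{\beta-\alpha}\asymp\frac{S\cdot G}{S\cdot G_0},\qquad 1\le S\cdot G_0\le a^2 .$$
By \eqref{bounds} and \eqref{Q1}, $T/a^3\ll p^{\beta-\alpha}\ll aT$. We take $j=\beta-\alpha$, and for $C,u,v$ we take the twists of $\tilde D,u_0,v_0$ by $p^{-\alpha}$.
\end{proof}

\begin{cor}\label{moeb}
In Theorem \ref{inv}, assume $Z=E\times_{\PP^1}E'$ for separable maps $\varphi:E\to\PP^1$ and $\varphi':E'\to\PP^1$. Then there are a smooth genus one curve $\Gamma\subset E\times E^{(Q)}$ with \'etale projections $\pi_1,\pi_2$, and $\mu\in PGL_2(k)$, such that
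$$\varphi^{(Q)}\circ\pi_2=\mu\circ\varphi\circ\pi_1 ,$$
and $(x,\Fr^jx)\in\Gamma$ for $\gg|\Sigma|$ points $x$ in the projection of $\Sigma$ to $E$.
\end{cor}
\begin{proof}
The degrees of $u$ and $v$ are bounded. So some component $\tilde Z$ of $Z\times_CZ^{(Q)}$ contains $(z,\Fr^jz)$ for $\gg|\Sigma|$ points $z\in\Sigma$. Its image $\Gamma\subset E\times E^{(Q)}$ is separable of bounded degree over both factors. It contains $\gg T^{9/11}$ points of the group $\{(h,\Fr^jh):h\in H\}$. By Lemma \ref{sidon} it is a translate of an elliptic curve, so its projections are \'etale. The same holds for the image $\Gamma'\subset E'\times E'^{(Q)}$.

The preimages of $Z$ and $Z^{(Q)}$ in $\Gamma\times\Gamma'$ are smooth and ample, hence irreducible. Both contain $\tilde Z$, so they coincide. Each of them is a fiber product of $\Gamma$ and $\Gamma'$ over $\PP^1$. It follows that $\varphi\pi_1$ and $\varphi^{(Q)}\pi_2$ have the same fibers. Both are separable, so they differ by an automorphism of $\PP^1$.
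\end{proof}

\section{Finite orbits and the Frobenius endomorphism}

We now assemble the curves of Corollary \ref{moeb} into the graph of an isomorphism $X\to X^{(Q)}$. Write $X'=X^{(Q)}$, and mark the corresponding objects on $X'$ by a prime. For $\mu\in PGL_2(k)$ put
$$Y(Q,\mu)=\{(x,y)\in X\times X' : f_2'(y)=\mu f_2(x),\ \ \mu(\br(f_1x))\cap\br'(f_1'y)\ne\emptyset\}.$$
By Lemma \ref{ram}, the second condition says that $(f_1x,f_1'y)$ lies on a curve of bounded bidegree which is finite over both factors. So $Y(Q,\mu)$ is a surface of bounded degree, finite over $X$ and $X'$. For a component $Y$ with projections $\pi,\pi'$ we consider two properties of a point $b\in\PP^1$.

\begin{quote}
(I) The fiber of $f_1\pi$ over $b$ contains a smooth genus one curve which is \'etale over a fiber of $f_1$ and over a fiber of $f_1'$.

(II) The fiber of $f_2\pi$ over $b$ contains a smooth genus one curve.
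\end{quote}

As $Q$ and $\mu$ vary, the data $(X',f_1',f_2',Y)$ form a bounded family, and both properties are constructible. So each property either holds at the geometric generic point of $\PP^1$, or holds at only $O(1)$ points.

\begin{lem}\label{graph}
If (I) and (II) hold at the geometric generic point, $Y$ is the graph of an isomorphism $\sigma:X\to X'$ with $\sigma^*F_i'=F_i$ for $i=1,2$.
\end{lem}
\begin{proof}
Let $L$ be the separable closure of $k(X)$ in $k(Y)$. The separable part of a finite morphism between genus one curves is \'etale. So $L$ becomes unramified over the geometric generic fiber of $f_i$. \'Etale covers are insensitive to purely inseparable extensions of the ground field, so $L$ is unramified along every curve which is not a fiber of $f_i$. This holds for $i=1$ and $i=2$. By purity and the simple connectedness of $X$ we get $L=k(X)$. Thus $\pi$ is purely inseparable, and so is $\pi'$ for the same reason.

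Let $\mathcal C$ be the normalization of the image of $(f_1\pi,f_1'\pi')$. Its two projections $m,m'$ to $\PP^1$ are purely inseparable. The curve in (I) is the whole reduced geometric generic fiber of $Y$, and it is the graph of an isomorphism $\theta$ of fibers with $f_2'\theta=\mu f_2$. So $\mu$ identifies the branch divisors of $f_2$ and $f_2'$ on these fibers.

Sending $b$ to the branch divisor $f_{2*}(R|_{E_b})$ is a morphism $\PP^1\to|\cO(2d)|$ which pulls the hyperplane class back to a class of degree $R\cdot F_2=2d$. The same holds on $X'$. Hence $\deg m=\deg m'$. Since $(m,m')$ is birational onto its image, both maps are isomorphisms.

The scheme of isomorphisms $\theta$ with $f_2'\theta=\mu f_2$ is unramified over $k(\mathcal C)$, because $f_2$ and $f_2'$ are separable on the fibers. Our $\theta$ is Galois invariant, so it is defined over $k(\mathcal C)$. It gives a birational map of K3 surfaces, which is an isomorphism.
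\end{proof}

We call an orbit $\Omega$ \emph{$Q$-thick} if, for $i=1$ or $i=2$, it meets at least $Q^{1/2}$ smooth fibers $f_i^{-1}(b)$ with $t_i(b)\ge Q^{4/5}$.

\begin{thm}\label{frob}
Let $\Omega\subset X(k)$ be a finite orbit of $\Aut(X)$ with sufficiently many points. Then there is a split Frobenius $\Phi_Q$ such that $\Phi_Q$ fixes every point of $\Omega$ and $\Omega$ is $Q$-thick.
\end{thm}

\begin{proof}
Put $M=|\Omega|$. We fix a large power $T_0$ of $2$ and then take $M$ large.

\medskip
\noindent{\bf Step 1: overlapping fibers.}
By Lemma \ref{few}, all but $o(M)$ points of $\Omega$ lie on smooth fibers of both fibrations. After exchanging the indices if necessary, at least $0.45M$ of them satisfy $t_2(f_2x)\le t_1(f_1x)$. Call an $A_1$-orbit $\cc\subset\Omega$ in a smooth fiber \emph{popular} if at least a quarter of its points are of this kind. The popular orbits contain at least $M/5$ points.

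The \emph{scale} of $\cc$ is the power $T$ of $2$ with $T\le|\cc|<2T$. For a popular $\cc$ of scale $T\geq T_0$, the set
$$V(\cc)=f_2(\cc)\cap\Lambda_2(2T)$$
has at least $T/(4d)$ points. A \emph{partner} of $\cc$ is a popular $\cc'$ of the same scale, in an unlinked fiber, with $|V(\cc)\cap V(\cc')|\ge T^{9/11}$. If $n$ popular orbits of scale $T$ without a partner lie in pairwise unlinked fibers, Lemma \ref{small} gives
$$\frac{nT}{4d}-n^2T^{9/11}\le|\Lambda_2(2T)|\ll T^{7/6}.$$
Since $\frac13+\frac9{11}<\frac76$, this fails when $n$ is a large constant times $T^{1/6}$. So these orbits lie in $O(T^{1/6})$ fibers.

\medskip
\noindent{\bf Step 2: labels.}
Assume $\cc\subset E_b$ has scale $T\ge T_0$ and a partner $\cc'\subset E_{b'}$. Choose origins in $\cc$ and $\cc'$. Apply Corollary \ref{moeb} to $E_b\times_{\PP^1}E_{b'}$, with $\Sigma$ the set of its points in $\cc\times\cc'$ which lie over $V(\cc)\cap V(\cc')$. We obtain $Q=p^j\ll T^{13/11}$, an element $\mu$, and a curve $\Gamma_\cc$ as in (I). There are $\gg T^{9/11}$ points $x\in\cc$ with
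\begin{equation}\label{good}
(x,\Fr^jx)\in\Gamma_\cc,\qquad f_2(x)\in\Lambda_2(2T).
\end{equation}
Since the projections of $\Gamma_\cc$ are \'etale, $\mu$ identifies the two branch loci. So $\Gamma_\cc$ lies in a component $Y$ of $Y(Q,\mu)$. We make one such choice for each $\cc$ and call $(Q,\mu,Y)$ its \emph{label}.

Fix $T$ and $Q$. For each $\mu$ occurring in a label, the set
$$\Lambda_\mu=\{c\in\Lambda_2(2T):c^Q=\mu(c)\}$$
has $\gg T^{9/11}$ points. Two of these sets share at most two points. As $\frac76-\frac9{11}=\frac{23}{66}<\frac9{11}$, inclusion--exclusion shows that only $O(T^{23/66})$ elements $\mu$ occur. Consequently $O(T^{23/33})$ points lie in more than one $\Lambda_\mu$. There are $O(\log T)$ values of $Q$, so there are $O(T^{23/66}\log T)$ labels of scale $T$.

Let $\delta$ be given by Lemma \ref{few} for $\varepsilon=1/10$. We discard the popular orbits of scale less than $T_0$, which lie in boundedly many fibers. We discard those of scale greater than $2M^{1/2}/\delta$, which lie in at most $\delta M^{1/2}/2$ fibers. At each remaining scale $T$ we discard the orbits without a partner, and those whose label occurs in at most $T^{3/5}$ fibers. These lie in $O(T^{0.96})$ fibers, so in $O(M^{0.48})$ fibers over all scales. By Lemma \ref{few}, the orbits which we keep contain at least $M/10$ points. For each of their labels, (I) holds at more than $T^{3/5}$ points, and so it holds generically.

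\medskip
\noindent{\bf Step 3: some label also satisfies (II) generically.}
Suppose not. Fix a scale $T$, and let $M_T$ be the number of points in the remaining orbits of that scale. For such an orbit $\cc$, with label $(Q,\mu,Y)$, let $\cc^*$ be the set of $x$ in \eqref{good} such that $c=f_2(x)$ satisfies three conditions:
\begin{quote}
$c$ lies in only one of the sets $\Lambda_{\mu}$ attached to $T$ and $Q$; \\
property (II) fails for $Y$ at $c$; \\
$t_2(c)\ge T^{2/3}$.
\end{quote}
These conditions exclude $O(T^{23/33}+1+T^{7/9})=o(T^{9/11})$ values of $c$. So $|\cc^*|\gg T^{9/11}$, and the union $\Omega^*$ of the sets $\cc^*$ has $\gg T^{-2/11}M_T$ points.

Consider an $A_2$-orbit over a point $c$ which meets $\Omega^*$. By the first condition, only $O(\log T)$ labels occur among its points in $\Omega^*$. For a fixed label, the corresponding points $(x,\Fr^jx)$ lie in a coset of a subgroup of order $t_2(c)$ in $f_2^{-1}(c)\times f_2^{-1}(c)^{(Q)}$. They also lie on the fiber of $Y$ over $c$. By the second condition and Lemma \ref{sidon} there are $O(t_2(c)^{1/2})$ of them. By the third condition, $\Omega^*$ contains a proportion $O(T^{-1/3}\log T)$ of this $A_2$-orbit. Hence
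$$M_T\ll M\,T^{2/11-1/3}\log T .$$
The sum over the scales $T\ge T_0$ is less than $M/10$ if $T_0$ is large. This is a contradiction.

\medskip
\noindent{\bf Step 4: the Frobenius is split.}
Take a label $(Q,\mu,Y)$, of scale $T$, given by Step 3. By Lemma \ref{graph}, $Y$ is the graph of an isomorphism $\sigma$. Put $\Phi=\sigma^{-1}\circ\Fr^j$. Then $\Phi^*F_i=QF_i$, and $\Phi$ fixes $\gg T^{9/11}$ points of every $\cc$ with this label. There is an automorphism $\iota$ of $A_1$, preserving the height, such that $\Phi\tau_s=\tau_{\iota s}\Phi$. It belongs to a finite group independent of $\Omega$.

Let $\cc\subset E_b$ have our label, and let $x\in\cc$ be fixed by $\Phi$. The point $\tau_sx$ is fixed exactly when $\iota s-s$ vanishes at $b$. So this happens on a subgroup of $A_1$ of index $O(T^{2/11})$. If $\iota\ne1$, choose $s$ in a fixed basis of $A_1$ with $s_0=\iota s-s\ne0$. Then $ns_0$ vanishes at $b$ for some $1\le n\ll T^{2/11}$. The section $ns_0$ has $O(n^2)$ zeros, so there are only $O(T^{6/11})$ such $b$. But our label occurs in more than $T^{3/5}$ fibers. Hence $\iota=1$.

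By \eqref{span}, $\Phi$ is split. It commutes with $\Aut(X)$ and fixes a point of $\Omega$, so it fixes all of them. Finally $Q\ll T^{13/11}$ gives $T\ge Q^{4/5}$ and $T^{3/5}\ge Q^{1/2}$. So $\Omega$ is $Q$-thick.
\end{proof}

\section{Transitivity over finite fields}

In the next three statements $X$ is defined over a finite field, $X_0/\F_q$ is the model given by $\Phi_q$, and $Q$ is a large power of $q$. The fibrations $f_i$ and their translations are defined over $\F_q$. A smooth fiber over a point of $\PP^1(\F_Q)$ is called \emph{full} if $A_i$ acts transitively on its $\F_Q$-points.

\begin{lem}\label{full}
Each $f_i$ has at least $Q/10$ full fibers.
\end{lem}
\begin{proof}
Write $J$ for the Jacobian, $A=A_i$, and $U\subset\PP^1$ for the locus of smooth fibers. For $c\in U(\F_Q)$ let $I(c)$ be the index of the image of $A$ in $J_c(\F_Q)$. By Lemma \ref{small}, $I(c)>Q^{1/5}$ for only $O(Q^{14/15})$ points $c$. It remains to bound, for primes $\ell\le Q^{1/5}$, the number $N_\ell$ of $c$ with $\ell\mid I(c)$.

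\medskip
\noindent{\bf The case $\ell=p$.}
If the generic fiber is supersingular, $N_p=0$. Otherwise the \'etale quotient of $J[p]$ defines a character of the fundamental group of the ordinary locus with values in $\F_p^*$. The prime $p$ divides $|J_c(\F_Q)|$ exactly when $J_c$ is ordinary and this character is trivial on the Frobenius at $c$.

The character is geometrically non-trivial. If the $j$-invariant is not constant, this is because the Igusa curve of level $p$ has positive genus for $p\ge13$, \cite{Ig}. If it is constant, all singular fibers have type $II$. The monodromy is then the group $\mu_6$ of automorphisms of the fiber, which acts non-trivially on the points of order $p$. So $N_p\le Q/2+O(Q^{1/2})$ by the Weil bound.

\medskip
\noindent{\bf The case $\ell\ne p$.}
The sheaf $\mathcal M=\ell^{-1}A/A$ on $U$ is an extension of $A/\ell A$ by $J[\ell]$. Let $V\to U$ be the \'etale cover of degree $(\ell^2-1)\ell^r$ which parametrizes the linear forms $\mathcal M\to\F_\ell$ that are non-zero on $J[\ell]$. It is tame, since $p\geq5$. By Kummer theory, $J_c[\ell]/(\Fr_c-1)\mathcal M_c$ is the cokernel of $A\to J_c(\F_Q)/\ell$. So if $\ell\mid I(c)$, there are at least $(\ell-1)\ell^r$ rational points of $V$ over $c$.

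We claim that every geometric component of $V$ has degree at least $\ell^4$ over $U$. The argument is the usual one of Bashmakov, \cite{Ba}. Put $K=k(U)$, $L=K(J[\ell])$ and $G=\Gal(L/K)$. Take a linear form, and let $\chi\ne0$ be its restriction to $J[\ell]$. Its orbit under the absolute Galois group $\Gal_L$ has $[A:A_\chi]$ elements, where $A_\chi$ consists of the $s$ whose Kummer homomorphism $\Gal_L\to J[\ell]$ is killed by $\chi$.

Let $\mathcal K$ be the largest $G$-submodule of $\ker\chi$. The image of a Kummer homomorphism is $G$-stable. So the image of $A_\chi$ in $H^1(K,J[\ell]/\mathcal K)$ comes from $H^1(G,J[\ell]/\mathcal K)$. This group has order at most $\ell^2$, because the Sylow $\ell$-subgroup of $G$ is cyclic. Therefore
$$[A:A_\chi]\ge\ell^{-2}\,\bigl|\operatorname{coker}\bigl((J/\mathcal K)(K)\to J(K)\bigr)\bigr| ,$$
where the map is induced by multiplication by $\ell$. If $\mathcal K=0$, the cokernel has order $\ell^r$.

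Assume $\mathcal K$ has order $\ell$. The curve $J/\mathcal K$ has a fiber $I_\ell$ wherever $J$ has a fiber $I_1$, and an additive fiber wherever $J$ has a fiber $II$. An isogeny of degree prime to $p$ preserves the Hodge bundle, hence the degree of the discriminant. So there is no fiber $I_1$. Then $J$ has $j$-invariant $0$ and monodromy $\mu_6$, and $\mathcal K$ is a $\Z[\zeta_3]$-submodule. The isogeny $J/\mathcal K\to J$ is thus multiplication by an element of $\Z[\zeta_3]$ of norm $\ell$, and the cokernel has order $\ell^{r/2}$. Since $r\ge12$, the claim follows.

By the Hurwitz formula, the sum of the genera of the components of $V$ is $O(\deg V)$. The Weil bound now gives
$$N_\ell\le(\ell+1)\ell^{-4}Q+O(\ell Q^{1/2}).$$
The sum of $(\ell+1)\ell^{-4}$ over all primes is less than $0.3$, and the error terms add up to $O(Q^{9/10})$. So at least $(0.2-o(1))Q$ fibers are full.
\end{proof}

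\begin{lem}\label{weil}
Let $\cc\subset E_b(\F_Q)$ and $\cc'\subset E_{b'}(\F_Q)$ be $A_1$-orbits in unlinked fibers. The number of $(x,x')\in\cc\times\cc'$ with $f_2(x)=f_2(x')$ is $|\cc||\cc'|/Q+O(Q^{1/2})$.
\end{lem}
\begin{proof}
Choose origins so that $H=\cc\times\cc'$ is a subgroup of $B(\F_Q)$, where $B=E_b\times E_{b'}$. Let $n$ be its index. The Lang isogeny induces an \'etale isogeny $B/H\to B$ of degree $n$, and a point of $B/H$ is rational exactly when its image lies in $H$. The preimage of $E_b\times_{\PP^1}E_{b'}$ is smooth and ample, so it is geometrically connected, of genus $O(n)$. It has $Q+O(nQ^{1/2})$ rational points. Dividing by $n$ and using $|B(\F_Q)|=Q^2+O(Q^{3/2})$ gives the result.
\end{proof}

\begin{prop}\label{unique}
The set $X_0(\F_Q)$ contains at most one $Q$-thick orbit.
\end{prop}
\begin{proof}
Let $\Omega$ be such an orbit, say for $i=1$. It contains $n=\lceil Q^{1/3}\rceil$ orbits $\cc_l$ of $A_1$ with $|\cc_l|\ge Q^{4/5}$, lying in pairwise unlinked fibers. Let $\nu_l$ be the image under $f_2$ of the uniform probability measure on $\cc_l$. Then $\sum_c\nu_l(c)^2\le dQ^{-4/5}$. For $l\ne m$, Lemma \ref{weil} gives
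$$\sum_c\nu_l(c)\nu_m(c)=Q^{-1}+O(Q^{-11/10}).$$
So the average $\nu$ of the $\nu_l$ satisfies $\sum_c\nu(c)^2\le(1+o(1))/Q$. By the Cauchy--Schwarz inequality its support has at least $(1-o(1))Q$ points.

Hence $\Omega$ contains all rational points of all but $o(Q)$ full fibers of $f_2$. By Lemma \ref{full} it is then $Q$-thick for $i=2$ as well. So this conclusion holds for both fibrations, whichever index we start from. Two $Q$-thick orbits therefore meet a common full fiber, and they are equal.
\end{proof}

\begin{thm}\label{main}
Assume $p\ge13$ and $X$ satisfies $(*)$.

(1) If $X$ is defined over a finite field, $\Aut(X)$ acts transitively on $P_n$ for all sufficiently large $n$. Apart from these sets there are only finitely many finite orbits in $X(k)$.

(2) If $X$ is not defined over a finite field, there are only finitely many finite orbits in $X(k)$.
\end{thm}
\begin{proof}
By Lemma \ref{few}, Theorem \ref{frob} applies to all but finitely many finite orbits. In case (2) there is no split Frobenius, so the assertion follows.

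In case (1), an orbit to which Theorem \ref{frob} applies lies in $X_0(\F_{q^m})$ and is $q^m$-thick for some $m$, by Lemma \ref{split}. It is contained in $P_n$ for a divisor $n$ of $m$, and it is then $q^n$-thick. For large $n$, the set $P_n$ is non-empty and avoids the finitely many exceptional orbits. So every orbit in $P_n$ is $q^n$-thick, and there is only one by Proposition \ref{unique}. The remaining sets $P_n$ have finitely many points in total.
\end{proof}

Together with Proposition \ref{ss}, this gives the following.

\begin{cor}\label{sscor}
Let $X$ be a supersingular K3 surface over $\overline{\F}_p$ with $p>13$. Outside a finite set, two points $x$ and $y$ lie in the same orbit of $\Aut(X)$ if and only if $\F_q(x)=\F_q(y)$.
\end{cor}

\begin{rem}\label{field}
For a supersingular $X$, the crystalline Torelli theorem, \cite{Og2}, identifies $\F_q$ with the field of definition of the period subspace of $(NS(X)^*/NS(X))\otimes k$. In particular $q=p^2$ when the Artin invariant is $1$.

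More generally, let the Artin invariant be $\sigma_0$, and suppose an automorphism acts on the two-forms by a scalar $\zeta$ of degree $2\sigma_0$ over $\F_p$. By the computation in \cite{J}, Section 3, its eigenvalues on the discriminant space are the $2\sigma_0$ conjugates of $\zeta$. The period is then a sum of eigenlines, so it is defined over $\F_p(\zeta)$. Also $\zeta\in\F_q$ by Lemma \ref{split}. Hence $q=p^{2\sigma_0}$. This applies to the supersingular reductions in \cite{J}, Theorem 4.7.
\end{rem}

\begin{ex}
Assume $p\equiv3$ modulo $4$ and $p\ge19$. The Fermat quartic
$$x_0^4+x_1^4+x_2^4+x_3^4=0$$
is supersingular of Artin invariant $1$. It is a quotient of the Fermat surface of degree $p+1$, whose second cohomology is spanned by lines defined over $\F_{p^2}$. So the equation above is the model $X_0$ over $\F_q=\F_{p^2}$. For every large $n$, any point whose field of definition over $\F_{p^2}$ is $\F_{p^{2n}}$ can be carried to any other such point by an automorphism. When $n$ is a large prime, this orbit has
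$$p^{4n}+22p^{2n}-p^4-22p^2$$
points.
\end{ex}

\end{document}
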